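\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\Y}{\mathcal Y}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\p}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

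\title[Tetrahedral Fermat equations]{The integral Hasse principle for stacky curves associated to tetrahedral Fermat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an unconditional asymptotic formula for the number of generalized Fermat equations $Ax^2=By^3+Cz^3$ with coefficients at most $T$ that have a primitive integer solution. These equations define stacky curves of genus $3/4$. Among those that are everywhere locally soluble, the proportion with an integral point is asymptotic to a positive constant times $(\log T)^{-1/6}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A conic over $\Q$ with points over every completion has a rational point, so counting soluble conics is a local problem. For the conics $Ax^2+By^2=Cz^2$ it was solved by Guo \cite{Guo} for squarefree coprime coefficients and by Loughran, Rome and Sofos \cite{LRS} in general; see also \cite{FI}. These conics are the simplest \emph{spherical} generalized Fermat equations
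\[
Ax^p+By^q=Cz^r,\qquad 1/p+1/q+1/r>1.
\]
The primitive solutions of such an equation are the integral points of a stacky curve of genus less than $1$, and here local information need not suffice.

\begin{definition}
A stacky curve $\Y$ over $\Z$ is \emph{everywhere locally soluble} if it has points over $\R$ and over every $\Z_p$. Such a curve satisfies the \emph{integral Hasse principle} if $\Y(\Z)\neq\emptyset$.
\end{definition}

Failures of this principle were found by Darmon and Granville \cite[\S8]{DG} and by Bhargava and Poonen \cite{BP}. Santens \cite{San} showed that in genus less than $1$ they are all explained by descent. Duque-Rosero, Keyes, Kobin, Roy, Sankar and Wang \cite{DKKRSW} asked how often they occur. They proved that a positive proportion of the everywhere locally soluble equations $x^2+By^2=Cz^n$ are soluble when $n=3$, and for primes $n>3$ under a Cohen--Lenstra hypothesis. Local solubility in other signatures is studied in \cite{KK,KPSS}.

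This article determines the number of globally soluble equations in the tetrahedral signature,
\begin{equation}\label{eq:main}
Ax^2=By^3+Cz^3 .
\end{equation}
Let $\Y_{A,B,C}$ be the associated stacky curve. Among triples of nonzero integers with $|A|,|B|,|C|\le T$, let $N(T)$ count those with $\Y_{A,B,C}(\Z)\ne\emptyset$, and let $N^\loc(T)$ count those for which $\Y_{A,B,C}$ is everywhere locally soluble.

For nonzero $A,B,C\in\Z_p$, let $r_p$ be the number of roots of $B\theta^3+C$ in $\Q_p$. Let $t_p$ be the number of square classes taken by $y-\theta z$ in the algebra $\Q_p[\theta]/(B\theta^3+C)$, as $(x,y,z)$ runs over the primitive $\Z_p$-solutions of \eqref{eq:main} with $x\ne0$. Put
\[
\sigma_p=\int_{\Z_p^3}\frac{t_p}{1+r_p}\,dA\,dB\,dC,\qquad
\sigma_p^\loc=\operatorname{vol}\{(A,B,C)\in\Z_p^3:\Y_{A,B,C}(\Z_p)\ne\emptyset\}.
\]

\begin{thmx}\label{thm:A}
As $T\to\infty$,
\[
N(T)\sim \mathfrak c\,\frac{T^3}{\sqrt{\log T}},\qquad
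\mathfrak c=\frac{8}{\sqrt\pi}\prod_p\Big(1-\frac1p\Big)^{-1/2}\sigma_p>0 .
\]
\end{thmx}

\begin{thmx}\label{thm:B}
As $T\to\infty$,
\[
N^\loc(T)\sim \mathfrak c^\loc\frac{T^3}{(\log T)^{1/3}},\qquad
\mathfrak c^\loc=\frac{8}{\Gamma(2/3)}\prod_p\Big(1-\frac1p\Big)^{-1/3}\sigma^\loc_p>0,
\]
where the product is taken in increasing order of $p$. Hence
\[
\frac{N(T)}{N^\loc(T)}\sim\frac{\mathfrak c}{\mathfrak c^\loc}\,(\log T)^{-1/6}.
\]
\end{thmx}

In particular the integral Hasse principle fails for 100\% of the everywhere locally soluble curves in this family, in contrast with the family of \cite{DKKRSW}. The exponent $1/3$ is the one suggested by the work of Loughran and Smeets \cite{LS}, and the densities $\sigma_p^\loc$ are computed in \cite{KK}. The exponent $1/2$ cannot be seen from local solubility. We know of no earlier asymptotic formula in the literature for the number of soluble equations of a spherical signature other than $(2,2,2)$.

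\subsection{Approach via descent}
By a theorem of Beukers \cite{Beu}, the primitive solutions of a spherical equation fall into finitely many parametrized families. For \eqref{eq:main} these come from conics $\CC_\alpha$, indexed by the square class $\alpha$ of $B(y-\theta z)$ in $K=\Q(\theta)$, where $B\theta^3+C=0$. We call a class that occurs an \emph{admissible twist}. We first count equations weighted by their number of admissible twists, and then remove the weight.

\begin{thmx}\label{thm:C}
For all but $o(N(T))$ of the equations counted by $N(T)$, there is exactly one admissible twist. That is, a single conic accounts for all the primitive solutions.
\end{thmx}

The exponent in Theorem~\ref{thm:A} has a simple source. At a prime $p\parallel A$ with $p\nmid 6BC$, the class $\alpha$ must ramify at one of the $r_p$ primes of degree one above $p$. The conic $\CC_\alpha$ then has a $\Q_p$-point half of the time, and $r_p/2$ has mean $1/2$. To prove this we combine the use of reciprocity familiar from the count of conics \cite{Guo,FI} with Poisson summation over square classes, in the manner of \cite{FLN}. Fields whose $L$-functions have zeros near $1$ are discarded by a zero-density theorem, as in \cite{PTW}. The weight is removed by a weighted second moment.

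\subsection{Statistics of class groups}
If $\Cl(K)[2]$ were usually large, the admissible twists could be concentrated on few equations. Our second moment tolerates only a small power of $\log T$ here, and we prove a bound of that strength.

\begin{thmx}[Corollary~\ref{cor:class}]\label{thm:D}
Fix $\varepsilon>0$. For all but $o(T^2)$ pairs of nonzero integers with $|B|,|C|\le T$,
\[
\#\Cl\big(\Q(\sqrt[3]{C/B})\big)[2]\le(\log T)^\varepsilon .
\]
\end{thmx}

Shnidman and Siad \cite{SS}, building on \cite{ABS}, computed the mean $2$-torsion of the fields $\Q(\sqrt[3]n)$ ordered by $n$. Our fields correspond to only $O(T^2)$ of the integers $n\le T^3$, so that result does not apply. We instead count binary quartic forms on the quadric $I=0$, as Ruth \cite{Ruth} did for Selmer groups. Our forms are subject to congruence conditions whose modulus is as large as their coefficients.

The method does not remove the Cohen--Lenstra hypothesis from \cite{DKKRSW}, and it does not treat the signatures $(2,3,4)$ and $(2,3,5)$.

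\subsection{Structure of the paper}
Section~\ref{sec:prelim} fixes notation and states the results that we quote. Section~\ref{sec:local} describes the local points, and Section~\ref{sec:descent} carries out the descent. Theorem~\ref{thm:D} is proved in Section~\ref{sec:class}. In Section~\ref{sec:count} we count admissible twists for fixed $B$ and $C$. In Section~\ref{sec:stats} we sum over $B$ and $C$ to obtain Theorems~\ref{thm:A}, \ref{thm:B} and~\ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Generalized Fermat equations}
The stack $\Y_{A,B,C}$ is the quotient of the surface \eqref{eq:main}, with the origin removed, by $\mathbb G_m$ acting with weights $(3,2,2)$. Over $\overline\Q$ it is a projective line with three $\mu_2$-points, so its genus is $3/4$. It has a point over $\Z$ or $\Z_p$ exactly when \eqref{eq:main} has a primitive solution there, meaning one whose coordinates generate the unit ideal. It always has real points. The substitution $(y,z)\mapsto(-y,-z)$ changes the sign of $A$, so for global questions we may take $A>0$.

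Put $F(y,z)=By^3+Cz^3$ and $\ell(y,z)=B(y-\theta z)$, so that $\Nm\ell(y,z)=B^2F(y,z)$. For a place $v$ of $\Q$ let
\[
K_v=\Q_v[\theta]/(B\theta^3+C),\qquad H_v=K_v^\times/K_v^{\times2}.
\]
An element $\zeta\in K_v$ has the form $\ell(y,z)$ if and only if $\Tr(\theta\zeta)=0$. For $\alpha\in K_v^\times$ we therefore consider the smooth conic
\[
\CC_\alpha:\ \Tr(\theta\alpha\xi^2)=0
\]
in the projective plane of $K_v$. Put $\epsilon_v(\alpha)=1$ if it has a $\Q_v$-point, and $\epsilon_v(\alpha)=-1$ otherwise. This sign depends only on $\alpha$ modulo $\Q_v^\times K_v^{\times2}$. We have $\epsilon_\infty=1$, because $K_\infty=\R\times\mathbb C$.

\subsection{Preliminaries from algebraic number theory}
In global statements, $B$ and $C$ are nonzero integers and $C/B$ is not a cube. We write
\[
K=\Q(\theta),\qquad H=K^\times/K^{\times2},\qquad h=\#\Cl(K)[2],\qquad S=\{2,3\}\cup\{p:p^2\mid BC\},
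\]
and let $H^0\subset H$ be the subgroup of classes of square norm. Hilbert reciprocity gives
\begin{equation}\label{eq:recip}
\prod_v\epsilon_v(\alpha)=1\qquad(\alpha\in H).
\end{equation}
For odd $p$, a class is \emph{unramified at $p$} if it has even valuation at every prime above $p$. These classes form a subgroup $H_p^\ur\subset H_p$.

\begin{lemma}\label{lem:classes}
Exactly $4h$ classes in $H$ have even valuation at every prime. For $q\ge1$, at most $4h\cdot8^{\#S+\omega(q)}$ classes in $H^0$ are unramified at all $p\nmid 6BCq$.
\end{lemma}

\begin{proof}
The first group is an extension of $\Cl(K)[2]$ by the units modulo squares, which have order $4$. Above each $p$ there are at most $8$ patterns of valuations modulo $2$. If $p\mid BC$ and $p\notin S$, then $p$ is totally ramified in $K$, so a class of square norm is unramified at $p$.
\end{proof}

Let $s_v$ be the number of field factors of $K_v$. Then $2^{s_p}=2(1+r_p)$, and $\#H_p^\ur=2^{s_p}$ for odd $p$. Let $(\ ,\ )_v$ be the product of the Hilbert symbols of the factors. For a function $f_v$ on $H_v$ put
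\[
\widehat f_v(\beta)=2^{-s_v}\sum_{\alpha\in H_v}f_v(\alpha)(\alpha,\beta)_v .
\]
If $|f_v|\le1$ then $|\widehat f_v|\le64$. For odd $p$, the indicator function of $H_p^\ur$ is its own transform. By class field theory \cite[(8.6.10)]{NSW}, $H$ is discrete and cocompact in $\prod'_vH_v$ and is its own annihilator. Since $\#H_v=4^{s_v}|2|_v^{-3}$, our local measures multiply to the self-dual measure. So if $f_p=\one_{H_p^\ur}$ for almost all $p$, Poisson summation reads
\begin{equation}\label{eq:poisson}
\sum_{\alpha\in H}\prod_vf_v(\alpha)=\sum_{\beta\in H}\prod_v\widehat f_v(\beta).
\end{equation}

Let $\chi$ be the nontrivial character modulo $3$. Let $\rho_K$ be the two-dimensional Artin representation with $L$-function $\zeta_K/\zeta$. Its trace at $p\nmid6BC$ is $r_p-1$, which vanishes when $p\equiv2\pmod 3$. For $\beta\in H^0$, let $\chi_\beta$ be the character of $K(\sqrt\beta)/K$, and let $\rho_\beta$ be its induction to $\Q$. At an unramified prime, $\rho_\beta$ has trace
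\[
a_\beta(p)=\sum_{\p\mid p,\ \deg\p=1}\chi_\beta(\p).
\]
We have $H^0=H^1(\Q,G)$, where $G$ is the Klein four-group whose nontrivial elements are permuted like the conjugates of $\theta$. The $S_3$-module $G$ is irreducible and $H^1(S_3,G)=0$. Hence for $\beta\ne1$ the representation $\rho_\beta$ has image $G\rtimes S_3=S_4$ and is irreducible. It is cuspidal automorphic by \cite[Theorem 14.2]{JPSS}, and so is $\rho_\beta\otimes\chi$. The dihedral representation $\rho_K$ is also cuspidal automorphic.

\subsection{Preliminaries from analytic number theory}
We need the Landau--Selberg--Delange method in the following uniform form.

\begin{theorem}[{\cite[Theorem 13.2]{Kou}}]\label{thm:LSD}
Fix $k\ge1$ and $0\le\kappa\le k$. Let $Q\ge3$, and let $f$ be multiplicative with $|f|\le\tau_k$. Suppose that for every $j$,
\[
\sum_{p\le Y}f(p)\log p=\kappa Y+O_j\big(Y(\log Y)^{-j}\big)\qquad(Y\ge Q).
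\]
Let $\log Y\ge(\log Q)^2$. If $\kappa=0$, then $\sum_{n\le Y}f(n)\ll_j Y(\log Q)^{O_j(1)}(\log Y)^{-j}$ for every $j$. If $\kappa>0$, then
\[
\sum_{n\le Y}f(n)=\frac{Y(\log Y)^{\kappa-1}}{\Gamma(\kappa)}\bigg(\prod_p\Big(1-\frac1p\Big)^\kappa\sum_{i\ge0}\frac{f(p^i)}{p^i}+O\Big(\frac{(\log Q)^{O(1)}}{\log Y}\Big)\bigg).
\]
The implied constants depend on $f$ and $Q$ only through those in the hypothesis.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{KM}}]\label{thm:KM}
Fix $n$. Consider $T^{O(1)}$ distinct cuspidal automorphic representations of $\GL_n$ over $\Q$ of conductor $T^{O(1)}$, which satisfy the Ramanujan bound and have the same gamma factors. For $\sigma\ge3/4$ and $U\ge2$, their $L$-functions have in total $\ll U^{O(1)}T^{O(1-\sigma)}$ zeros with $\operatorname{Re}s\ge\sigma$ and $|\operatorname{Im}s|\le U$.
\end{theorem}

We also use two standard upper bounds. If $f\ge0$ is multiplicative, supported on squarefree integers and bounded on primes, then by \cite[Theorem 01]{HT}
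\begin{equation}\label{eq:upper}
\sum_{n\le Y}f(n)\ll\frac{Y}{\log Y}\exp\Big(\sum_{p\le Y}\frac{f(p)}p\Big)\qquad(Y\ge2).
\end{equation}
Fix a nonzero integer polynomial $D$ in four variables, and fix $k,\eta>0$. If $Y\ge2$ and $\Omega\subset[-Y,Y]^4$ is a box with all sides at least $Y^\eta$, then
\begin{equation}\label{eq:divisor}
\sum_{f\in\Omega\cap\Z^4,\ D(f)\ne0}\tau(|D(f)|)^k\ll\operatorname{vol}(\Omega)(\log Y)^{O(1)}.
\end{equation}
This is van der Corput's bound. It follows by counting in residue classes from Landreau's inequality $\tau(n)^k\ll\sum_{d\mid n,\,d\le n^{\eta'}}\tau(d)^{O(1)}$, which holds for every fixed $\eta'>0$ \cite{Lan}.

\section{Local solubility}\label{sec:local}

In this section $B$ and $C$ are nonzero elements of $\Z_p$.

\begin{definition}
For $k\ge0$, let $W_p(k)\subset H_p$ be the set of classes $\ell(y,z)$, where $(x,y,z)\in\Z_p^3$ is primitive, $x\ne0$, and $ax^2=F(y,z)$ for some $a$ with $v_p(a)=k$.
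\end{definition}

Suppose that $p\nmid6BC$, and let $\p\mid p$ have degree one. Let $E_\p$ be the coset of $H_p^\ur$ consisting of the classes with odd valuation at $\p$ only. Write $K_p=K_\p\times K'$. For a unit $u=(u_\p,u')$ put
\[
\eta_\p(u)=\Big(\frac{\Nm_{K'/\Q_p}u'}{p}\Big).
\]
This is a nontrivial character of $H_p^\ur$, and different primes $\p$ give different characters.

\begin{proposition}\label{prop:local}
\begin{enumerate}
\item[(i)] The set $W_p(k)$ is stable under $\Z_p^\times$, and $\epsilon_p=1$ on it. If $v_p(A)=k$, then $\Y_{A,B,C}(\Z_p)\ne\emptyset$ if and only if $W_p(k)\ne\emptyset$. The number $\lambda_p(k)=t_p/(1+r_p)$ depends on $A$ only through $k$, and
\[
\widehat\one_{W_p(k)}(1)=\lambda_p(k)\quad(p\text{ odd}),\qquad \widehat\one_{W_2(k)}(1)=2\lambda_2(k).
\]
\item[(ii)] If $p>3$ and $p^2\nmid BC$, then $W_p(0)=H_p^\ur$, so $\lambda_p(0)=1$.
\item[(iii)] If $p\nmid6BC$, then $W_p(1)=\{\alpha\in\bigcup_\p E_\p:\epsilon_p(\alpha)=1\}$. Moreover
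\[
\epsilon_p(\alpha u)=\epsilon_p(\alpha)\eta_\p(u)\qquad(\alpha\in E_\p,\ u\in H_p^\ur),
\]
so $\lambda_p(1)=r_p/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Proof of (i): if $\alpha=\ell(y,z)$, then $\xi=1$ lies on $\CC_\alpha$. Stability follows from the substitution $(a,x,y,z)\mapsto(u^3a,x,uy,uz)$. The norm of $\ell(y,z)$ is $a$ modulo squares. Hence $\Z_p^\times/\Z_p^{\times2}$ acts freely on $W_p(k)$, and each orbit contains one class of norm $A$. After rescaling $x$ by a unit, the classes of norm $A$ are those counted by $t_p$. This gives the two formulas. Finally, a primitive solution with $x=0$ can be moved to one with $x\ne0$, since $F$ has simple roots.

Proof of (ii): suppose first that $p\parallel BC$. Then $K_p$ is a totally ramified field, and the norm identifies $H_p$ with $\Q_p^\times/\Q_p^{\times2}$. The set $W_p(0)$ contains $\ell(1,0)$ or $\ell(0,1)$, consists of classes of unit norm, and is stable under $\Z_p^\times$. So it equals $H_p^\ur$.

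Now let $p\nmid6BC$. If $(y,z)$ is primitive, then at most one prime above $p$ divides $\ell(y,z)$, namely $(p,\theta-y/z)$. This prime has degree one, and it divides $\ell(y,z)$ to the power $v_p(F(y,z))$. For $k\le1$ the pair $(y,z)$ in the definition of $W_p(k)$ is primitive, since otherwise $p\mid x$ as well. Thus
\[
W_p(0)\subset H_p^\ur,\qquad W_p(1)\subset\bigcup_\p E_\p .
\]
Conversely, if $\alpha$ is a unit then $\CC_\alpha$ has good reduction. So it has a point $\xi\in\Z_p[\theta]$ with $p\nmid\xi$ and $\Nm\xi\neq0$. Write $\alpha\xi^2=\ell(y,z)$. Then $(y,z)$ is primitive, because $\Z_p[\theta]/p$ is reduced, and $F(y,z)=\Nm\alpha\cdot(\Nm\xi/B)^2$. Hence $\alpha\in W_p(0)$.

Proof of (iii): one inclusion was just shown. Let $\alpha\in E_\p$ with $\epsilon_p(\alpha)=1$. Then $\alpha\xi^2=\ell(y,z)$ for an invertible $\xi$, which we scale so that $\min(v_p(y),v_p(z))\in\{0,1\}$. If the minimum were $1$, then $\ell(y,z)$ would have odd valuation at primes of total degree at least $2$. So $(y,z)$ is primitive and $v_p(F(y,z))$ is odd, which gives $\alpha\in W_p(1)$.

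Represent a class in $E_\p$ by $(pu_\p,\alpha')$, with $u_\p$ and $\alpha'$ units. The form defining $\CC_\alpha$ is the orthogonal sum of a unary form of valuation $1$ and the unimodular binary form $\Tr_{K'/\Q_p}(\theta\alpha'\xi'^2)$. It is isotropic exactly when the binary form is. The discriminant of the binary form is $\Nm_{K'/\Q_p}\alpha'$ times a unit independent of $\alpha$. The formula follows.
\end{proof}

\section{Descent for global points}\label{sec:descent}

\begin{definition}
For an integer $A>0$, let $\Sigma_A$ be the set of $\alpha\in H$ of positive norm that lie in $W_p(v_p(A))$ for every prime $p$. Put
\[
R(A)=\#\Sigma_A,\qquad \lambda(A)=\prod_p\lambda_p(v_p(A)).
\]
\end{definition}

By Lemma~\ref{lem:classes} we have $R(A)\le4h\cdot8^{\omega(6ABC)}$. The next statement identifies $\Sigma_A$ with the set of admissible twists. It is an explicit case of the descent in \cite{Beu} and \cite[Theorem 1.1]{San}.

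\begin{proposition}\label{prop:descent}
The set $\Sigma_A$ consists of the classes $\ell(y,z)$ of the primitive integer solutions of \eqref{eq:main}. In particular, $\Y_{A,B,C}(\Z)\ne\emptyset$ if and only if $R(A)\ge1$.
\end{proposition}

\begin{proof}
A primitive solution has $x\ne0$, since $F$ is irreducible, so its class lies in $\Sigma_A$.

Conversely, let $\alpha\in K^\times$ represent a class in $\Sigma_A$. Comparing signs and valuations gives $\Nm\alpha=Ar^2$ with $r\in\Q^\times$. To a vector $\xi$ on the cone over $\CC_\alpha$, attach the solution $\pi(\xi)=(x,y,z)$ of \eqref{eq:main} given by
\[
\ell(y,z)=\alpha\xi^2,\qquad x=r\Nm(\xi)/B .
\]
Scaling $\xi$ scales $\pi(\xi)$ with weights $(3,2,2)$. Let $U_p\subset\CC_\alpha(\Q_p)$ be the open set of points having a representative $\xi$ for which $\pi(\xi)$ is a primitive vector of $\Z_p^3$.

Since $\alpha\in W_p(v_p(A))$, there is a primitive triple $(x',y,z)$ with $\ell(y,z)=\alpha\xi^2$, $ax'^2=F(y,z)$ and $v_p(a)=v_p(A)$. The first coordinate of $\pi(\xi)$ has the same valuation as $x'$, so $U_p\ne\emptyset$. For almost all $p$, every $\xi\in\Z_p[\theta]\smallsetminus p\Z_p[\theta]$ on the cone has primitive image, as in the proof of Proposition~\ref{prop:local}(ii). For these primes $U_p=\CC_\alpha(\Q_p)$.

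By the Hasse principle and weak approximation for conics, some rational point lies in every $U_p$. A rational representative $\xi$ has primitive image at almost all primes. Multiplying it by powers of the remaining primes makes $\pi(\xi)$ a primitive integer solution of class $\alpha$.
\end{proof}

\section{Class groups of pure cubic fields}\label{sec:class}

For coprime squarefree positive integers $b,c$ with $bc>1$, write $h(b,c)=\#\Cl(\Q(\sqrt[3]{b/c}))[2]$. In this section $X$ is large and $\LL=\log X$.

\begin{theorem}\label{thm:class}
Let $1\le P\le\LL^{10}$, and consider the pairs $(b,c)$ as above with $X/P\le b\le X$ and $c\le X$.
\begin{enumerate}
\item[(i)] The sum of $h(b,c)$ over these pairs is $\ll X^2\LL^{O(1)}$.
\item[(ii)] If $P$ and $\varepsilon>0$ are fixed, then $h(b,c)\le\LL^\varepsilon$ for all but $o(X^2)$ of them.
\end{enumerate}
\end{theorem}

\subsection{Binary quartic forms}
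We write binary quartic and cubic forms as
\[
g=\sum_{i=0}^4\binom4i a_iu^{4-i}v^i,\qquad f=\sum_{i=0}^3\binom3i f_iu^{3-i}v^i .
\]
The words integral, primitive and content refer to the vectors $(a_i)$ and $(f_i)$. We use the invariants
\begin{gather*}
I(g)=a_0a_4-4a_1a_3+3a_2^2,\qquad J(g)=\det(a_{i+j})_{0\le i,j\le2},\\
D(f)=f_0^2f_3^2-6f_0f_1f_2f_3+4f_0f_2^3+4f_1^3f_3-3f_1^2f_2^2 .
\end{gather*}
For $t\ge1$ put $\|g\|_t=\max_i|a_i|t^{4-2i}$ and $\|f\|_t=\max_i|f_i|t^{3-2i}$.

Let $q$ be squarefree, and put $\psi(q)=\#\PP^1(\Z/q)=\prod_{p\mid q}(p+1)$. Given $\xi\in\PP^1(\Z/q)$, change coordinates by $\SL_2(\Z)$ so that $\xi=(0:1)$. In these coordinates define the lattices
\[
\Lambda_{q,\xi}=\{g:\ q\mid a_1,a_2,a_3,\ \ q^2\mid a_4\},\qquad \Lambda'_{q,\xi}=\{f:\ q\mid f_2,f_3\}.
\]
The conditions are preserved by substitutions that fix $(0:1)$ modulo $q$, so the lattices are well defined. If $f\in\Lambda'_{q,\xi}$, then $q\mid D(f)$. A primitive $f$ lies in $\Lambda'_{q,\xi}$ for at most four $\xi$, because $\xi$ is its multiple root modulo each prime $p\mid q$ other than $3$.

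Let $\PGL_2$ act on quartics by substitution divided by the square of the determinant. This action preserves $I$ and $J$. The next lemma adapts the usual parametrization of $2$-Selmer groups; compare \cite[\S3.1]{BS}.

\begin{lemma}\label{lem:param}
For an absolute constant $c_0>0$, there are at least $c_0h(b,c)-1$ pairwise $\PGL_2(\Q)$-inequivalent integral quartics $g$ with the following properties:
\begin{itemize}
\item $I(g)=0$ and $J(g)=-4b^2c$;
\item $g$ has no root in $\PP^1(\Q)$;
\item $g\in\Lambda_{b,\xi}$ for some $\xi$;
\item $g$ is $\PGL_2(\R)$-equivalent to $4(b^2c)^{1/3}u(u^3+v^3)$.
\end{itemize}
\end{lemma}

\begin{proof}
The form $g_0=4u(cu^3+bv^3)$ has all these properties except the second. Its stabilizer in $\PGL_2$ acts on its roots by double transpositions, so it is the group $G$ attached to $K=\Q(\sqrt[3]{b/c})$. Over a field $k\supset\Q$, the orbits with the same invariants as $g_0$ correspond to the kernel of $H^1(k,G)\to H^1(k,\PGL_2)$. The roots of a form are the corresponding $G$-torsor.

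Let $\Gamma\subset H^0$ be the group of classes that have even valuation everywhere and are trivial in $H_2$ and $H_3$. By Lemma~\ref{lem:classes}, $\#\Gamma\gg h(b,c)$. Let $\gamma\in\Gamma$. It is also trivial at $\infty$ and at the primes $p>3$ dividing $bc$, since the norm is injective on $H_v$ there.

For $p\nmid6bc$, the form $g_0$ has unit discriminant, and $\gamma$ is given by an unramified cocycle with values in $\PGL_2(\Z_p^\ur)$. By Lang's theorem and Hensel's lemma, this cocycle is a coboundary in that group. So over $\Q_p$ the class $\gamma$ corresponds to the orbit of a $\Z_p$-integral form.

By the Hasse principle for $H^1(\Q,\PGL_2)$, the class $\gamma$ corresponds to a rational orbit. As $\PGL_2$ has class number one, this orbit contains an integral form $g$ that is $\PGL_2(\Z_p)$-equivalent to $g_0$ for all $p\mid6bc$. Thus $g$ lies in some $\Lambda_{b,\xi}$. If $\gamma\ne1$, then $g$ has no rational root.
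\end{proof}

\begin{lemma}\label{lem:planes}
Let $\Pi\subset\Lambda_{b,\xi}$ be a lattice of rank $2$ on which $I$ vanishes, and suppose that it contains a form with no rational root. Then there are a factorization $b=b_1b_2$ and a primitive $f\in\Lambda'_{b_1,\xi}$ with $D(f)\ne0$, such that $\Pi$ has covolume $\gg b\,b_2^2\|f\|_t^2$ with respect to $\|\cdot\|_t$.
\end{lemma}

\begin{proof}
For a cubic $f\ne0$, consider the space
\[
\Pi_f=\{g:\ g_{uu}f_{vv}-2g_{uv}f_{uv}+g_{vv}f_{uu}=0\},
\]
which depends $\SL_2$-equivariantly on $f$. When $f_0=1$, solving the linear equations gives the following basis in the coordinates $(a_i)$:
\[
\big(1,\,0,\,-f_2,\,-\tfrac12(3f_1f_2+f_3),\,-3f_2^2\big),\qquad
\big(0,\,1,\,2f_1,\,3f_1^2,\,6f_1f_2-2f_3\big).
\]
A plane with basis $(1,0,y_2,y_3,y_4)$, $(0,1,z_2,z_3,z_4)$ is totally isotropic for $I$ exactly when
\[
y_4=-3y_2^2,\qquad 4z_3=3z_2^2,\qquad z_4=4y_3-6y_2z_2 ,
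\]
that is, exactly when it is one of the planes just displayed. Every rational plane has a basis of this shape after a change of coordinates, because the Jacobian of two independent quartics is nonzero. Hence $\Pi\otimes\Q=\Pi_f$ for a primitive integral $f$.

If $D(f)=0$, a rational change of coordinates gives $f_2=f_3=0$. The coefficients of $uv^2$ and $v^3$ in the equation of $\Pi_f$ then give $a_4f_0=a_4f_1=0$. So every form in $\Pi$ would have a rational root. Thus $D(f)\ne0$.

The ten $2\times2$ minors $p_{ij}$ of the displayed basis have degree at most $2$ in $f_1,f_2,f_3$. They homogenize to a quadratic map $f\mapsto\Phi(f)\in\bigwedge^2\Pi_f$ with
\[
(p_{01},p_{03},p_{14},p_{34})=(f_0^2,\,3f_1^2,\,3f_2^2,\,f_3^2).
\]
The map $\Phi$ is equivariant up to a factor that is a unit on $\SL_2\times\PP^3$. Such a unit is constant, so $\Phi$ is equivariant. The wedge of a basis of $\Pi$ equals $\mu\Phi(f)$ for some $\mu\in\Q^\times$, and so the covolume is $\gg|\mu|\,\|f\|_t^2$.

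To bound $\mu$ we may assume that $\xi=(0:1)$. The definition of $\Lambda_{b,\xi}$ gives
\[
\mu f_0^2,\ 3\mu f_1^2\in b\Z,\qquad 3\mu f_2^2,\ \mu f_3^2\in b^3\Z .
\]
Since $f$ is primitive, $3\mu\in b\Z$. Put $b_1=\gcd(b,f_2,f_3)$ and $b_2=b/b_1$. Then $b_2^3\mid3\mu$, so $3|\mu|\ge b\,b_2^2$.
\end{proof}

We also need to count cubic forms in the lattices $\Lambda'_{q,\xi}$, with $q$ nearly as large as the square of the coefficients.

\begin{lemma}\label{lem:level}
Put $P_1=\exp((\log\LL)^2)$. Suppose that $t\le\LL^{O(1)}$, $Z\ge\sqrt X\,\LL^{-O(1)}$ and $1\le Y\le X/P_1$. Then, with $q$ squarefree,
\[
\sum_{Y\le q<2Y}\ \sum_{\xi}\#\{f\in\Lambda'_{q,\xi}:\|f\|_t\le Z\}\ll Z^4 .
\]
\end{lemma}

\begin{proof}
The invariant alternating form $f_0f_3'-3f_1f_2'+3f_2f_1'-f_3f_0'$ is nondegenerate. It is $O(\|f\|_t\|f'\|_t)$, and it is divisible by $q$ on $\Lambda'_{q,\xi}$. So the successive minima of this lattice satisfy $m_1m_4\gg q$ and $m_2m_3\gg q$. Their product is $\asymp q^2$, whence $m_im_{5-i}\asymp q$. With $W=2Y/Z$ we obtain
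\[
\#\{\|f\|_t\le Z\}\asymp\prod_i\Big(1+\frac Z{m_i}\Big)\asymp\frac{Z^4}{q^2}\prod_i\Big(1+\frac{q/Z}{m_i}\Big)\ll\frac{Z^4}{Y^2}\,\#\{\|f\|_t\le W\},
\]
where both counts are in $\Lambda'_{q,\xi}$.

It remains to show that there are $O(Y^2)$ triples $(q,\xi,f)$ with $f\in\Lambda'_{q,\xi}$ and $\|f\|_t\le W$. Those with $f=0$ number $\sum_q\psi(q)\ll Y^2$. Otherwise write $f=ef'$, where $e\ge1$ and $f'$ is primitive with coefficients at most $W'/e$, and $W'=Wt^3$. Put $d=\gcd(q,e)$. Then $q/d$ divides $D(f')$, and given $q$ and $f$ there are at most $4\psi(d)$ choices of $\xi$.

For $D(f')\ne0$ we use \eqref{eq:divisor}. The forms with $D(f')=0$ are products $l^2l'$ of integral linear forms, so there are $O((W'/e)^2)$ of them. The number of triples with $f\ne0$ is therefore
\[
\ll\sum_{e\le W'}\sum_{d\mid e}\psi(d)\Big(\frac{W'^4}{e^4}\LL^{O(1)}+\frac Yd\cdot\frac{W'^2}{e^2}\Big)\ll(W'^4+YW'^2)\LL^{O(1)}.
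\]
This is $O(Y^2)$, because $W'^2\ll Y\LL^{O(1)}/P_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:class}}
Let $\mathcal B$ be any set of squarefree integers in $[X/P,X]$, and let $b\in\mathcal B$. By reduction theory for $\GL_2(\Z)$, each form in Lemma~\ref{lem:param} may be taken to be
\[
g(u,v)=(b^2c)^{1/3}g^*\big((u+sv)/t,\,tv\big),
\]
where $|s|\le1/2$, $t\ge1$ is a power of $2$, and $g^*$ lies in a fixed compact set. Since $1\le|a_0|\ll Xt^{-4}$, we have $t\ll X^{1/4}$. The $t^2$ forms $g(u+jv,v)$ with $0\le j<t^2$ are distinct, and they all have $\|\cdot\|_t\ll X$. Their content is at most $2$, since its cube divides $4b^2c$. Hence
\begin{equation}\label{eq:reduce}
\sum_{c\le X}h(b,c)\ll X+\sum_t t^{-2}\sum_\xi\#\mathcal G(b,\xi,t),
\end{equation}
where $\mathcal G(b,\xi,t)$ is the set of $g\in\Lambda_{b,\xi}$ with $I(g)=0$, $\|g\|_t\ll X$, content at most $2$, and no rational root.

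Cover $\mathcal G(b,\xi,t)$ by $O(P^5)$ boxes of diameter $b/3$ for $\|\cdot\|_t$. We have $|I(g)|\le8\|g\|_t^2$, while $I$ is divisible by $b^2$ on $\Lambda_{b,\xi}$. So $I(g-g')=0$ for any two of our forms in one box. These forms therefore span a totally isotropic subspace, which has dimension at most $2$. If it is a line, it contains at most four of them. If it is a plane, Lemma~\ref{lem:planes} shows that it contains $\ll X^2/(b\,b_2^2\|f\|_t^2)$ of them. Thus
\[
\#\mathcal G(b,\xi,t)\ll P^6\Big(1+\sum_{b=b_1b_2}\sum_f\frac{X}{b_2^2\|f\|_t^2}\Big),
\]
where $f$ runs over the primitive forms in $\Lambda'_{b_1,\xi}$ with $D(f)\ne0$ and $b_2\|f\|_t\le\sqrt X$.

Let $\mathcal N(t,b_2,Z)$ count the pairs $(b_1,f)$ such that $b_1b_2\in\mathcal B$, and $f$ is a primitive form in some $\Lambda'_{b_1,\xi}$ with $D(f)\ne0$ and $\|f\|_t\le Z$. Each pair occurs above for at most $4\psi(b_2)$ points $\xi\in\PP^1(\Z/b)$. Summing \eqref{eq:reduce} over $b$ gives
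\begin{equation}\label{eq:master}
\sum_{b\in\mathcal B}\sum_{c\le X}h(b,c)\ll P^6\Big(X^2+X\sum_{t,\,b_2,\,Z}\frac{\psi(b_2)}{t^2b_2^2Z^2}\,\mathcal N(t,b_2,Z)\Big).
\end{equation}
Here $Z$ runs over the powers of $2$ with $t\le Z\le2\sqrt X/b_2$. The lower limit holds because $D(f)\ne0$ forces $(f_0,f_1)\ne(0,0)$.

\medskip
Proof of (i): since $b_1\mid D(f)$, the number $\mathcal N$ is at most the sum of $\tau(|D(f)|)$ over $\|f\|_t\le Z$ with $D(f)\neq0$. If $Z<X^{1/10}t^3$, we use $\mathcal N\le X^{o(1)}(Z^4+Z^3t^3)$. In this range $Z^2/t^2\ll X^{11/15}$ and $Zt\ll X^{3/4}$, so these terms contribute at most $X^{7/4+o(1)}$ to \eqref{eq:master}. In the remaining range, \eqref{eq:divisor} gives $\mathcal N\ll Z^4\LL^{c_1}$ for an absolute constant $c_1>0$. Summing over $Z$, $t$ and $b_2$ proves (i).

\medskip
Proof of (ii): we may assume that $\varepsilon<1$. Put $P_2=\exp(\LL^{\varepsilon/3})$. Let $\mathcal B$ consist of the squarefree $b\in[X/P,X]$ with a prime factor in $[P_1,P_2]$. By the upper bound sieve this omits $O(X\log P_1/\log P_2)=o(X)$ values of $b$.

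By the estimates above, the terms of \eqref{eq:master} with $t>\LL^{c_1+1}$ or $Z<\sqrt X\,\LL^{-c_1-1}$ contribute $O(X^2)$. We claim that the other terms satisfy
\begin{equation}\label{eq:claim}
\mathcal N(t,b_2,Z)\ll Z^4\LL^{2\varepsilon/3}.
\end{equation}
Granting this, \eqref{eq:master} is $O(X^2\LL^{2\varepsilon/3})$, and (ii) follows from Markov's inequality.

The forms $f$ with $\omega(D(f))>\LL^{\varepsilon/3}$ contribute at most
\[
2^{-\LL^{\varepsilon/3}}\sum_f\tau(|D(f)|)^2\ll Z^4
\]
to $\mathcal N$, by \eqref{eq:divisor}. Now consider the other forms. We have $b_2\le2\LL^{c_1+1}<P_1$, so $b_1=pq$ for a prime $p\in[P_1,P_2]$. Then $X/(Pb_2P_2)\le q\le X/P_1$, a range covered by $O(\LL^{\varepsilon/3})$ dyadic intervals. By Lemma~\ref{lem:level} there are $O(Z^4\LL^{\varepsilon/3})$ possible pairs $(q,f)$. For each of them there are at most $\LL^{\varepsilon/3}$ choices of $p\mid D(f)$. This proves \eqref{eq:claim}. \qed

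\subsection{Arbitrary coefficients}
From now on $T$ is large, $L=\log T$, and a \emph{pair} is a pair of nonzero integers $(B,C)$ with $|B|,|C|\le T$. For $1\le U\le L^3$, call a pair \emph{$U$-balanced} if $|B|\ge T/U$ and the powerful part of $BC$ is at most $U$. In that case $C/B$ is not a cube. At most $4T^2\tau(s)/s$ pairs have $s\mid BC$. Summing over powerful $s>U$, we see that all but $O(T^2U^{-1/3})$ pairs are $U$-balanced.

\begin{corollary}\label{cor:class}
There is an absolute constant $c_2$ such that $h\le L^{c_2}$ for all but $O(T^2/L)$ pairs. For each fixed $\varepsilon>0$, we have $h\le L^\varepsilon$ for all but $o(T^2)$ pairs.
\end{corollary}

\begin{proof}
Let $(B,C)$ be $U$-balanced. Write $|B|=B_0B_1$ and $|C|=C_0C_1$, where $B_1C_1$ is the powerful part of $BC$. Modulo cubes, $B_1/C_1$ equals $b'/c'$ for some $b',c'$ with $b'c'$ a squarefree divisor of $B_1C_1$. Then $h=h(b,c)$ with $b=B_0b'$ and $c=C_0c'$. This pair is covered by Theorem~\ref{thm:class} with $X=UT$ and $P=U^3$, and it arises from at most $4U^2$ pairs $(B,C)$.

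For the first assertion take $U=L^3$, and use Theorem~\ref{thm:class}(i) with Markov's inequality. For the second, use Theorem~\ref{thm:class}(ii) with $U$ fixed and exponent $\varepsilon/2$, and then let $U\to\infty$.
\end{proof}

\section{Counting admissible twists}\label{sec:count}

\subsection{Regular pairs}
Let $\delta>0$ be a small absolute constant, and put
\[
Q=L^{3/\delta},\qquad T_0=\exp(\sqrt L).
\]
Attach to a pair the representations $\rho_K$, $\rho_\beta$ and $\rho_\beta\otimes\chi$. Here $\beta$ runs over the nontrivial classes in $H^0$ that are unramified outside $6ABC$ for some $1\le A\le T$.

\begin{definition}
A pair is \emph{regular} if it is $L^3$-balanced, $h\le L^{c_2}$, and every attached representation $\rho$ satisfies
\begin{equation}\label{eq:SW}
\Big|\sum_{p\le Y}\operatorname{tr}\rho(\operatorname{Frob}_p)\log p\Big|\le Y^{1-\delta}\qquad(Q\le Y\le T),
\end{equation}
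where the sum is over the primes at which $\rho$ is unramified.
\end{definition}

\begin{lemma}\label{lem:regular}
If $\delta$ is small enough, then all but $O(T^2/L)$ pairs are regular.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:class}, only \eqref{eq:SW} needs attention. The pairs satisfying the other two conditions give $T^{O(1)}$ representations in all, of conductor $O(T^9)$ and with $O(1)$ possible gamma factors. By Theorem~\ref{thm:KM}, for small $\delta$ only $O(T^{1/2})$ of their $L$-functions have a zero with $\operatorname{Re}s\ge1-2\delta$ and $|\operatorname{Im}s|\le T^{2\delta}$.

For the others, the explicit formula \cite[Chapter 5]{IK}, truncated at height $Y^{2\delta}$, bounds the sum in \eqref{eq:SW} by $O(Y^{1-2\delta}L^2)$. This suffices for $Y\ge Q$. An exceptional representation determines $K$, and $K$ determines $C/B$ up to inversion and cubes. So each exception affects $O(T^{4/3})$ pairs, which gives $O(T^{11/6})$ pairs in total.
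\end{proof}

For the rest of this section $(B,C)$ is regular, and all estimates are uniform in $(B,C)$. Since $\prod_{p\in S}p\ll L^{3/2}$, any fixed number raised to the power $\#S$ is $L^{o(1)}$. So is any fixed power of $\log Q$.

\subsection{The first moment}
A \emph{weight} is a multiplicative function $w$ on squarefree integers such that $0\le w(p)\le2$, and $w(p)$ depends only on $p\bmod 3$ and on whether $p<T_0$.

We count admissible twists under some extra conditions, which will be needed for the second moment. Let $m\ge1$, and let $\gamma\in H^0$ be unramified outside $6BCm$. For each $p\mid6BCm$, let $V_p\subset W_p(v_p(m))$ be stable under $\Z_p^\times$. For $p\nmid6BCm$, let $E_p^\gamma$ be the union of the cosets $E_\p$ with $\chi_\gamma(\p)=1$. The number of these cosets is
\[
r_p^\gamma=\tfrac12\big(r_p+a_\gamma(p)\big).
\]
For squarefree $n$ coprime to $6BCm$, put
\[
R^*(n)=\#\{\alpha\in\Sigma_{mn}:\ \alpha\in V_p\text{ for }p\mid6BCm,\ \ \alpha\in E_p^\gamma\text{ for }p\mid n\}.
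\]

\begin{proposition}\label{prop:count}
Let $w$ be a weight and let $T_0\le Y\le T/m$. For every fixed $j$,
\[
\sum_{n\le Y}w(n)R^*(n)=\frac12\sum_{\beta\in\{1,\gamma\}}\ \prod_{p\mid6BCm}\widehat\one_{V_p}(\beta)\ \sum_{n\le Y}w(n)\prod_{p\mid n}\frac{r_p^\gamma}2+O_j\big(512^{\omega(m)}YL^{-j}\big).
\]
Here $n$ is squarefree and coprime to $6BCm$, and the sum over $\beta$ has one term if $\gamma=1$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:classes}, the terms with $n=1$ are absorbed by the error. Let $n>1$. Let $\Omega_n$ be the set of classes of positive norm that lie in $V_p$ for $p\mid6BCm$, lie in $E_p^\gamma$ for $p\mid n$, and are unramified elsewhere. By Proposition~\ref{prop:local},
\[
R^*(n)=\sum_{\alpha\in\Omega_n}\prod_{p\mid n}\frac{1+\epsilon_p(\alpha)}2
=2^{-\omega(n)}\sum_{n=n_1n_2}\ \sum_{\alpha\in\Omega_n}\prod_{p\mid n_1}\epsilon_p(\alpha).
\]
For $\alpha\in\Omega_n$ we have $\epsilon_v(\alpha)=1$ at every place $v\nmid n$. By \eqref{eq:recip}, the inner sum is therefore unchanged when $n_1$ and $n_2$ are exchanged. We restrict to $n_1<n_2$, double the result, and apply \eqref{eq:poisson}. The real place contributes a factor $1/4$, so
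\begin{equation}\label{eq:dual}
R^*(n)=\frac{2^{-\omega(n)}}2\sum_{\substack{n=n_1n_2\\ n_1<n_2}}\sum_\beta\ \prod_{p\mid6BCm}\widehat\one_{V_p}(\beta)\prod_{p\mid n_1}\widehat{\epsilon_p\one_{E_p^\gamma}}(\beta)\prod_{p\mid n_2}\widehat\one_{E_p^\gamma}(\beta),
\end{equation}
where $\beta\in H$ is unramified outside $6BCmn$.

We determine which $\beta$ contribute. All our functions at finite places are invariant under $\Z_p^\times$. So $(u,\beta)_p=(u,\Nm\beta)_{\Q_p}=1$ for every $p$ and every $u\in\Z_p^\times$. Then $\Q(\sqrt{\Nm\beta})$ is unramified at all primes, which means that $\beta\in H^0$.

For $p\mid n_1$, Proposition~\ref{prop:local}(iii) shows that the transform vanishes unless $\beta$ is ramified at $p$. Its absolute value is at most $3$. For $p\mid n_2$, the transform vanishes unless $\beta$ is unramified at $p$, and then
\[
\widehat\one_{E_p^\gamma}(\beta)=\sum_{\deg\p=1}\frac{1+\chi_\gamma(\p)}2\chi_\beta(\p)=\frac{a_\beta(p)+a_{\beta\gamma}(p)}2 .
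\]
In particular the classes $\beta\in\{1,\gamma\}$ occur only for $n_1=1$, and they give the main term.

Now fix $n_1\le\sqrt Y$ and $\beta\notin\{1,\gamma\}$. The variable $n_2$ runs over $n_1<n_2\le Y/n_1$. It is weighted by the multiplicative function $f$, supported on squarefree integers, with
\[
f(p)=\tfrac14w(p)\big(a_\beta(p)+a_{\beta\gamma}(p)\big)\quad\text{for }p\nmid6BCmn_1,\ p\le T,
\]
and $f(p)=0$ otherwise. Both $\beta$ and $\beta\gamma$ are nontrivial and unramified outside $6BCmn_1$, and $mn_1\le T$. So \eqref{eq:SW} applies to their representations and to the twists by $\chi$. The omitted primes change the prime sums by $O(L)$. Hence $f$ satisfies the hypothesis of Theorem~\ref{thm:LSD} with $\kappa=0$.

We bound the partial sums of $f$ of length less than $Y^{1/4}$ trivially, and the longer ones by that theorem. Since $\log Y\ge\sqrt L$, the sum over $n_2$ is $O_{j'}(YL^{-j'}/n_1)$ for every $j'$. By Lemma~\ref{lem:classes}, there are at most $8^{\omega(m)+\omega(n_1)}L^{O(1)}$ classes $\beta$. By Proposition~\ref{prop:local}(ii),
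\begin{equation}\label{eq:badfactors}
\prod_{p\mid6BCm}|\widehat\one_{V_p}(\beta)|\le64^{\#S+\omega(m)}.
\end{equation}
The total error is thus
\[
\ll512^{\omega(m)}YL^{O(1)-j'}\sum_{n_1\le T}\frac{24^{\omega(n_1)}}{n_1},
\]
which is acceptable when $j'$ is large.
\end{proof}

Let $\mathcal M$ be the set of positive integers $m$ such that $p^2\mid m$ for every prime factor $p\nmid6BC$ of $m$. Every $A>0$ is uniquely a product
\begin{equation}\label{eq:mn}
A=mn,\qquad m\in\mathcal M,\quad n\text{ squarefree and coprime to }6BCm .
\end{equation}
For fixed $k$, comparison with Euler products gives
\begin{equation}\label{eq:msum}
\sum_{m\in\mathcal M}\frac{k^{\omega(m)}}m\le L^{o(1)},\qquad \sum_{m\in\mathcal M}m^{-2/3}\le T^{o(1)}.
\end{equation}

\begin{corollary}\label{cor:first}
For every weight $w$, and with $n$ as in \eqref{eq:mn},
\[
\sum_{A\le T}w(n)R(A)=\sum_{A\le T}w(n)\lambda(A)+O(T/L).
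\]
Both sums are at most $TL^{-1+o(1)}\exp\big(\sum_{p\le T,\ p\nmid6BC}w(p)r_p/2p\big)$.
\end{corollary}

\begin{proof}
By \eqref{eq:msum}, at most $T^{5/6+o(1)}$ integers $A\le T$ have $m>\sqrt T$. Each contributes at most $T^{o(1)}$ to either sum. For $m\le\sqrt T$, apply Proposition~\ref{prop:count} with $\gamma=1$, $V_p=W_p(v_p(m))$ and $Y=T/m$. By Proposition~\ref{prop:local}, the main term is $\sum_nw(n)\lambda(mn)$; the factor $1/2$ cancels the extra factor at $p=2$. Now sum over $m$ using \eqref{eq:msum}. The upper bound follows from \eqref{eq:upper} and \eqref{eq:badfactors}.
\end{proof}

\subsection{Equations with several admissible twists}

\begin{proposition}\label{prop:second}
If $(B,C)$ is regular and $h\le L^{1/60}$, then
\[
\sum_{A\le T,\ R(A)\ge2}R(A)\le TL^{-1/2-1/120+o(1)}.
\]
\end{proposition}

\begin{proof}
Sums over primes in this proof omit the divisors of $6BC$ and any primes at which $\gamma$ ramifies. Let $i\in\{1,2\}$, let $3\le Y\le T$, and let $\gamma\ne1$ be as in Proposition~\ref{prop:count}. By \eqref{eq:SW} and partial summation,
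\begin{equation}\label{eq:means}
\sum_{\substack{p\le Y\\ p\equiv i\ (3)}}\frac{r_p}p=\frac12\log\log Y+o(\log L),\qquad
\sum_{\substack{p\le Y\\ p\equiv i\ (3)}}\frac{r_p^\gamma}p=\frac14\log\log Y+o(\log L).
\end{equation}

Call $A=mn\le T$ \emph{typical} if $n$ has a prime factor $p\ge T_0$ with $p\equiv2\pmod3$. Apply Corollary~\ref{cor:first} to the weight that is $0$ at these primes and $1$ at all others. Since $\log\log T_0=\frac12\log L$, the sum of $R(A)$ over atypical $A$ is at most
\[
TL^{-1+1/4+1/8+o(1)}=TL^{-5/8+o(1)}.
\]
So we may restrict to typical $A$.

Define a weight by $w(p)=4/5$ for $p\equiv1\pmod3$ and $w(p)=4/3$ otherwise. Corollary~\ref{cor:first}, applied to the weight $1/w$, gives
\begin{equation}\label{eq:inverse}
\sum_{A\le T}\frac{R(A)}{w(n)}\le TL^{-1+(5/4+3/4)/4+o(1)}=TL^{-1/2+o(1)}.
\end{equation}
We claim that
\begin{equation}\label{eq:pairs}
\sum_{A\text{ typical}}w(n)R(A)\big(R(A)-1\big)\le h\,TL^{-8/15+o(1)}.
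\end{equation}
If $R\ge2$ then $R\le\sqrt{R/w}\cdot\sqrt{wR(R-1)}$. By Cauchy--Schwarz, \eqref{eq:inverse} and \eqref{eq:pairs} bound the contribution of the typical $A$ by $h^{1/2}TL^{-31/60+o(1)}$, as required.

To prove \eqref{eq:pairs}, write an ordered pair of distinct elements of $\Sigma_A$ as $(\alpha,\alpha\gamma)$, with $1\ne\gamma\in H^0$. Factor $n=ab$, where $b$ is the product of the primes $p\mid n$ at which $\gamma$ ramifies. Then $\gamma$ is unramified outside $6BCmb$.

If $p\mid a$, then $\alpha$ and $\alpha\gamma$ lie in the same coset $E_\p$, and both have $\epsilon_p=1$. So $\eta_\p(\gamma)=1$. Since $\gamma$ has square norm, $\eta_\p(\gamma)=\chi_\gamma(\p)$. Thus $\alpha\in E_p^\gamma$.

If $p\mid b$, then $\alpha\in E_\p$ and $\alpha\gamma\in E_{\p'}$ for distinct primes $\p,\p'$ of degree one. So $p$ splits completely and $p\equiv1\pmod 3$. Also $\gamma$ has odd valuation exactly at $\p$ and $\p'$, which is one of three possible patterns above $p$. In particular, for typical $A$ we have $a\ge T_0$, and so $mb\le T/T_0$. By Lemma~\ref{lem:classes} and its proof, the number of possible $\gamma$ for given $m$ and $b$ is at most
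\[
4h\cdot8^{\#S+\omega(m)}\,3^{\omega(b)}.
\]

Fix $m$, $b$ and $\gamma$. We apply Proposition~\ref{prop:count} with $mb$ in place of $m$, with $Y=T/mb$, and with
\[
V_p=W_p(v_p(mb))\cap\gamma W_p(v_p(mb)).
\]
For $p\mid b$, the set $V_p$ lies in $E_\p\cup E_{\p'}$. On each of these cosets it is cut out by $\epsilon_p(\alpha)=\epsilon_p(\alpha\gamma)=1$. The two signs transform under $H_p^\ur$ by the distinct nontrivial characters $\eta_\p$ and $\eta_{\p'}$. So $V_p$ contains a quarter of each coset, and $|\widehat\one_{V_p}|\le1/2$.

By \eqref{eq:means}, the function $w(p)r_p^\gamma/2$ has mean $(4/5+4/3)/8=4/15$ on primes. By \eqref{eq:upper}, the sum of $w(a)$ over all possible $a$ and $\alpha$ is therefore at most
\[
64^{\omega(m)}2^{-\omega(b)}\frac T{mb}\Big(\log\frac T{mb}\Big)^{-11/15}L^{o(1)}+O_j\Big(512^{\omega(mb)}\frac T{mb}L^{-j}\Big).
\]
Multiply by $w(b)$ and sum over $\gamma$, $b$ and $m$. The error terms contribute $TL^{O(1)-j}$, which is negligible for large $j$. The main terms contribute at most
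\[
hTL^{o(1)}\sum_{m\in\mathcal M}\frac{512^{\omega(m)}}m\sum_{b\le T/mT_0}\frac{\phi(b)}b\Big(\log\frac T{mb}\Big)^{-11/15},
\]
where $\phi$ is multiplicative and supported on squarefree products of completely split primes $p\nmid6BC$, with $\phi(p)=3\cdot\frac12\cdot\frac45$. Thus $\phi(p)=\frac25r_p$ for $p\equiv1\pmod3$, and $\phi$ has mean $1/5$ by \eqref{eq:means}.

Put $Y_m=T/m$. The terms with $b\le\sqrt{Y_m}$ contribute at most $(\log Y_m)^{1/5-11/15}L^{o(1)}$ to the inner sum. For larger $b$, \eqref{eq:upper} shows that each dyadic interval has $\sum\phi(b)/b\le(\log Y_m)^{-4/5}L^{o(1)}$. These terms therefore contribute at most
\[
(\log Y_m)^{-4/5}L^{o(1)}\sum_{1\le i\ll\log Y_m}i^{-11/15}.
\]
In all, the inner sum is at most $(\log Y_m)^{-8/15}L^{o(1)}$. Summing over $m$ with \eqref{eq:msum}, whose second bound disposes of $m>\sqrt T$, proves \eqref{eq:pairs}.
\end{proof}

\section{Statistics}\label{sec:stats}

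\subsection{Averaging the local factors}
We treat the global and local counts together. In the global case put $\nu_p(k)=\lambda_p(k)$. In the local case put $\nu_p(k)=1$ if $W_p(k)\ne\emptyset$, and $\nu_p(k)=0$ otherwise. Let $\nu(A)=\prod_p\nu_p(v_p(A))$.

By Proposition~\ref{prop:local}, the numbers $\nu_p(k)$ are bounded, $\nu_p(0)=1$ for $p\notin S$, and
\begin{equation}\label{eq:nu}
\nu_p(1)=\kappa+\kappa'\chi(p)+\kappa''(r_p-1)\qquad(p\nmid6BC).
\end{equation}
Here $(\kappa,\kappa',\kappa'')$ is $(\frac12,0,\frac12)$ in the global case and $(\frac23,-\frac13,\frac13)$ in the local case. For any pair, put
\[
\mathfrak s_p=\Big(1-\frac1p\Big)^\kappa\sum_{k\ge0}\frac{\nu_p(k)}{p^k},\qquad \mathfrak S=\prod_{p\le Q}\mathfrak s_p .
\]

\begin{lemma}\label{lem:onepair}
Uniformly for regular pairs,
\[
\sum_{A\le T}\nu(A)=\frac{TL^{\kappa-1}}{\Gamma(\kappa)}\big(\mathfrak S+o(1+\mathfrak S)\big).
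\]
\end{lemma}

\begin{proof}
Write $A=dA'$, where $d$ is composed of primes in $S$ and $A'$ has no such prime factor. We have $\sum_dd^{-1/2}=L^{o(1)}$, so the terms with $d>T_0$ are negligible. For $d\le T_0$ we have $\log(T/d)=L(1+O(L^{-1/2}))$.

The function $A'\mapsto\prod_{p\mid A'}\nu_p(v_p(A'))$ is multiplicative. At powers of primes $p>T$, replace it by the coefficients of $\zeta(s)^\kappa$. By \eqref{eq:nu} and \eqref{eq:SW}, Theorem~\ref{thm:LSD} applies to it. Summing over $d$ gives the stated formula with $\prod_{p\le T}\mathfrak s_p$ in place of $\mathfrak S$.

Finally, $\prod_{Q<p\le T}\mathfrak s_p=1+o(1)$. This follows from \eqref{eq:nu} and \eqref{eq:SW}, because $S$ has no prime above $Q$ and $\sum_{p\mid BC,\,p>Q}1/p\ll L/Q$.
\end{proof}

\begin{lemma}\label{lem:average}
The mean of $\mathfrak S^2$ over all pairs is bounded. As $T\to\infty$, the mean of $\mathfrak S$ tends to
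\[
\prod_p\int_{\Z_p^2}\mathfrak s_p\,dB\,dC,
\]
and this product converges to a positive number.
\end{lemma}

\begin{proof}
Put $e_p=r_p-1$ if $p\nmid6BC$, and $e_p=0$ otherwise. This is a function of $(B,C)$ modulo $p$ with mean zero. We always have $\mathfrak s_p=O(1)$, and for $p\notin S$ we have
\begin{equation}\label{eq:sp}
\mathfrak s_p=1+\frac{\kappa'\chi(p)+\kappa''e_p}p+O\Big(\frac1{p^2}+\frac{\one_{p\mid BC}}p\Big).
\end{equation}
Hence $\int\mathfrak s_p=1+\kappa'\chi(p)/p+O(p^{-2})$. Each integral is positive, since \eqref{eq:main} has a primitive solution with $z=0$ whenever $A/B$ is the square of a unit. So the product converges and is positive.

We have $\sum_{L/2<p\le Q}1/p=O(1)$. So for an absolute constant $k$,
\[
\mathfrak S\ll k^{\#S}\cdot\prod_{p\mid BC}\Big(1+\frac kp\Big)\cdot\prod_{p\le L/2}\Big(1+\frac{\kappa''e_p}p\Big).
\]
Each of the three factors has bounded sixth moment. For the first two, expand the sixth power as a sum over squarefree $d$ with $d^2\mid BC$, respectively $d\mid BC$. The third has period at most $T$, and the mean of its sixth power over a period is $\prod_p(1+O(p^{-2}))$. H\"older's inequality now bounds the mean of $\mathfrak S^2$. The same argument bounds the mean square of $\mathfrak S_U=\prod_{p\le U}\mathfrak s_p$, uniformly for $U\le Q$.

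Fix $U\ge3$. The function $\mathfrak s_p$ is bounded, and it depends only on $B$ and $C$ modulo cubes of $p$-adic units. So the mean of $\mathfrak S_U$ tends to $\prod_{p\le U}\int\mathfrak s_p$. For the primes above $U$ we have three estimates:
\begin{itemize}
\item the proportion of pairs for which $S$ contains a prime above $U$ is $O(1/U)$;
\item the mean of $\sum_{p>U,\ p\mid BC}1/p$ is $O(1/U)$;
\item the mean square of $\sum_{U<p\le Q}e_p/p$ is $O(1/U+Q^{O(1)}/T)$, by the Chinese remainder theorem.
\end{itemize}
By \eqref{eq:sp}, the difference $\mathfrak S-\mathfrak S_U$ therefore tends to $0$ in probability when first $T\to\infty$ and then $U\to\infty$. Its mean square is bounded, so its mean also tends to $0$.
\end{proof}

\subsection{Proofs of the main theorems}
The set of $A\in\Z_p$ with $v_p(A)=k$ has measure $(1-1/p)p^{-k}$. Hence $\int\mathfrak s_p$ equals $(1-1/p)^{-1/2}\sigma_p$ in the global case and $(1-1/p)^{-1/3}\sigma_p^\loc$ in the local case. By Lemma~\ref{lem:average} and Cauchy--Schwarz, the sum of $1+\mathfrak S$ over any set of $o(T^2)$ pairs is $o(T^2)$. By Lemma~\ref{lem:regular}, the irregular pairs account for $O(T^3/L)$ triples $(A,B,C)$, and we discard them.

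\begin{proof}[Proof of Theorem~\ref{thm:B}]
In the local case, $\nu(A)$ is the indicator function of everywhere local solubility, by Proposition~\ref{prop:local}(i). Sum Lemma~\ref{lem:onepair} over the $(4+o(1))T^2$ regular pairs and apply Lemma~\ref{lem:average}. Multiplying by $2$ for the sign of $A$ gives the formula for $N^\loc(T)$. The last assertion follows from Theorem~\ref{thm:A}, proved next.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:A} and~\ref{thm:C}]
Corollary~\ref{cor:first} with $w=1$, and Lemma~\ref{lem:onepair}, give for every regular pair
\begin{equation}\label{eq:final}
\sum_{A\le T}R(A)=\frac T{\sqrt{\pi L}}\big(\mathfrak S+o(1+\mathfrak S)\big).
\end{equation}
By Lemma~\ref{lem:average},
\[
2\sum_{(B,C)\text{ regular}}\ \sum_{A\le T}R(A)\sim\mathfrak c\,\frac{T^3}{\sqrt L}.
\]
By Corollary~\ref{cor:class}, only $o(T^2)$ pairs have $h>L^{1/60}$. By \eqref{eq:final}, they contribute $o(T^3/\sqrt L)$ to this sum. For the other pairs, Proposition~\ref{prop:second} shows that the terms with $R(A)\ge2$ also contribute $o(T^3/\sqrt L)$.

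Thus $(\mathfrak c+o(1))T^3/\sqrt L$ triples have exactly one admissible twist, and $o(T^3/\sqrt L)$ have more than one. Both theorems now follow from Proposition~\ref{prop:descent}.
\end{proof}

\end{document}
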